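\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dibar}{\bar\partial}
\newcommand{\bs}{\setminus}
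\newcommand{\e}{\epsilon}

\begin{document}
\title[Stein manifolds as hypersurfaces]
{Stein manifolds as hypersurfaces \\ of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stein manifold of dimension $d\ge 2$ is biholomorphic to a
closed complex hypersurface in $\C^{d+1}$ if and only if its tangent bundle
is trivial (Theorem \ref{Main1}). In particular, every domain of holomorphy
in $\C^d$ embeds properly in $\C^{d+1}$; the theorem of Eliashberg, Gromov
and Sch\"urmann gives the dimension $[3d/2]+1$. The result follows from an
Oka principle for proper holomorphic embeddings in $\C^n$, $n\ge 3$, which
holds in codimension one (Theorem \ref{Main2}). The same principle yields
topologically knotted proper holomorphic embeddings of $\C^d$ in $\C^{d+1}$.
\end{abstract}
\maketitle

\section{Introduction}
Which complex manifolds can be given by a single equation in a Euclidean
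space? A nonsingular closed complex hypersurface in $\C^{d+1}$ is a Stein
manifold with trivial tangent bundle, and one may ask whether there is any
other restriction. For $d=1$ the condition on the tangent bundle is void, and
the question is Forster's problem of embedding open Riemann surfaces in
$\C^2$ (see \cite{Forster,FW}).

The known embedding theorems need much more room. Remmert, Bishop and
Narasimhan embedded every Stein manifold of dimension $d$ properly in
$\C^{2d+1}$. For $d\ge2$, Eliashberg and Gromov \cite{EG} and Sch\"urmann
\cite{Sch} reached the dimension $[3d/2]+1$, the best bound that is valid for
all Stein manifolds at once; see the survey \cite{Survey}. In codimension one
the general methods do not give injective maps. Bishop \cite{Bishop} found
proper holomorphic maps to $\C^{d+1}$, and Gromov and Eliashberg \cite{GE}
found immersions when the tangent bundle is trivial. Our starting point is the
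paper \cite{DF} of Drinovec Drnov\v sek and Forstneri\v c. They mapped strongly
pseudoconvex domains properly onto subvarieties, of any positive codimension,
in manifolds with a suitable exhaustion function. Their maps are made injective
by general position, which requires a target of dimension at least $2d+1$.

We answer the question in every dimension $d\ge 2$.

\begin{theorem}
\label{Main1}
A Stein manifold $S$ of dimension $d\ge2$ admits a proper holomorphic
embedding in $\C^{d+1}$ if and only if the complex vector bundle $TS$ is
topologically trivial.
\end{theorem}

\begin{corollary}
\label{examples}
Let $d\ge 2$. Each of the following manifolds of dimension $d$ is
biholomorphic to a closed complex hypersurface in $\C^{d+1}$:
\begin{itemize}
\item[(a)] a domain of holomorphy in $\C^d$;
\item[(b)] a contractible Stein manifold, or a Stein complex Lie group;
\item[(c)] a product of open Riemann surfaces;
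\item[(d)] a closed complex submanifold of $\C^N$ with trivial normal bundle;
\item[(e)] a Stein manifold with $c_1=0$, if $d\le 3$.
\end{itemize}
\end{corollary}

Theorem \ref{Main1} comes from an Oka principle. A {\em formal structure} on
a smooth immersion $F$ between complex manifolds is a continuous path
$\Theta_t$ $(0\le t\le1)$ of injective real linear maps of the tangent bundles,
covering $F$, such that $\Theta_0=dF$ and $\Theta_1$ is complex linear. We say
that $F$ is {\em stationary} at a point $x$ if $\Theta_t(x)$ does not depend on
$t$. If $F$ is stationary on an open set, then it is holomorphic there.
A {\em formal embedding} is a smooth proper embedding $F\colon S\to\C^n$ with a
formal structure. It is {\em holomorphic over} a compact polynomially convex
set $L\subset\C^n$ if $F^{-1}(L)$ is $\cO(S)$-convex and $F$ is stationary on a
neighborhood of $F^{-1}(L)$. This condition is void when $F^{-1}(L)$ is empty.

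\begin{theorem}
\label{Main2}
Let $S$ be a Stein manifold of dimension $d\ge 1$, and let $n>d$ and $n\ge3$.
Assume that $F\colon S\to\C^n$ is a formal embedding which is holomorphic over
a compact polynomially convex set $L$, possibly empty. Then there are a proper
holomorphic embedding $f\colon S\to\C^n$ and an open embedding
$\Psi\colon\C^n\to\C^n$ of class $\cC^1$ such that
\[
   \Psi\circ f=F.
\]
One can choose $f$ arbitrarily close to $F$ on $F^{-1}(L)$, and $\Psi$
arbitrarily close to the identity on $L$. The maps $F$ and $f$ are joined by a
path of smooth proper embeddings, continuous in the compact-open
$\cC^1$-topology.
\end{theorem}

We do not claim that $\Psi$ is surjective. Our concern is the case $n=d+1$,
but the proof does not depend on the codimension, and it also recovers the
bound $[3d/2]+1$ (see \S\ref{applications}).

In codimension one the map $\Psi$ detects knotting. Baader, Kutzschebauch and
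Wold \cite{BKW} constructed a knotted proper holomorphic disc in $\C^2$, and
the existence of a knotted copy of $\C$ in $\C^2$ is listed as open in
\cite[\S2.4]{Survey}. In higher dimensions we obtain the following.

\begin{corollary}
\label{knots}
Let $G$ be the group of a smooth knot in $\R^3$, and let $d\ge2$. There is a
proper holomorphic embedding $f\colon\C^d\to\C^{d+1}$ such that
$\pi_1(\C^{d+1}\bs f(\C^d))$ maps onto $G$. If the knot is nontrivial, no
homeomorphism of $\C^{d+1}$ takes $f(\C^d)$ to a hyperplane.
\end{corollary}

The proof of Theorem \ref{Main2} alternates between two constructions.
One enlarges the part of $\C^n$ over which $F$ is holomorphic, and the other
enlarges the part of $S$ on which it is holomorphic.

The first construction is responsible for properness, and it is the main new
tool. Instead of lifting the boundary of a given domain, as in \cite{DF}, we
re-embed the ambient space. Let $W$ be an analytic set defined near a strongly
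pseudoconvex compact set. We squeeze a larger such set into a small
neighborhood of the given one, by a smooth embedding which is holomorphic near
the preimage of $W$ (Proposition \ref{target}). The local model is a triangular
automorphism with large exponents. It stretches the added part into a thin
tail, which $W$ meets only in tiny separate pieces, and these pieces can be
moved independently. The smallness of the pieces is the phenomenon behind
Bishop's special analytic polyhedra \cite{Bishop}. The use of automorphisms to
push a boundary to infinity goes back to Stehl\'e \cite{Stehle}, and passing to
a subdomain of the source in order to keep injectivity is familiar from the
embedding theory of Riemann surfaces (see \cite{AlLo}).

The second construction (Proposition \ref{source}) uses automorphisms that
preserve one coordinate, together with the splitting lemma of Forstneri\v c
\cite{ACTA}. Automorphisms were used to avoid a compact set in
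\cite{FRitter,AFRW,Kusakabe}. The polynomial convexity that they require is
restored after each step by the main theorem of \cite{DF}. In both
constructions, critical levels are treated by the method of \cite{ACTA,DF} and
the $h$-principle for totally real immersions, in the spirit of \cite{FS}.

The assumption $n\ge3$ is used only in Lemma \ref{separation}, and Forster's
problem for $n=2$ is not settled here. In view of \cite{AFRW} one may also ask
the following.

\begin{question}
Does Theorem \ref{Main2} remain true if $\C^n$ is replaced by a Stein manifold
with the density property?
\end{question}

{\em Organization of the paper.}
In \S\ref{prelim} we collect the standard tools. The first construction
occupies \S\ref{convex} and \S\ref{sec-target}, and the second one
\S\ref{sec-source}. Critical levels are crossed in \S\ref{critical}.
We prove Theorem \ref{Main2} in \S\ref{proof} and deduce the other results in
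\S\ref{applications}.

\section{Convexity, caps and formal structures}
\label{prelim}
A property holds {\em near} a set if it holds on an open neighborhood of that
set. An immersion which is injective on a compact set is an embedding near it.
A {\em diffeotopy} is a compactly supported smooth path of diffeomorphisms that
starts at the identity. The unit disc is denoted by $\Delta$. When a coordinate
$\lambda$ has been singled out, we write
\[
   Q[c]=Q\cap\{\re\lambda\le c\}.
\]
Polynomially convex sets are understood to be compact. We use the following
facts (see \cite{Ho,Stout}). The first three also hold for $\cO(S)$-convexity
in a Stein manifold $S$.
\begin{itemize}
\item[(P1)] The hull $\wh K$ depends upper semicontinuously on $K$, and a
polynomially convex set has a basis of polynomially convex neighborhoods. If
$\varphi$ is plurisubharmonic near $\wh K$, then
$\max_{\wh K}\varphi=\max_K\varphi$.
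\item[(P2)] If $Y$ and $K$ are polynomially convex and $g$ is a holomorphic map
near $Y$, then $Y\cap g^{-1}(K)$ is polynomially convex. In particular, so is
every open and closed subset of $Y$.
\item[(P3)] If $K\subset Y$ are polynomially convex and $W$ is a closed analytic
subset of a neighborhood of $Y$, then $K\cup(W\cap Y)$ is polynomially convex.
\item[(P4)] A compact set $K\subset\R^l\times\C^k$ is polynomially convex if and
only if its fibers over $\R^l$ are. In that case every function which is
continuous near $K$ in $\R^l\times\C^k$, and holomorphic on the fibers, is a
uniform limit of polynomials on $K$.
\end{itemize}

\begin{theorem}
\label{splitting}
{\rm (Forstneri\v c \cite[Theorem 4.1]{ACTA})}
Let $A$ and $B$ be compact sets in a complex manifold such that $A\cup B$ has a
basis of Stein neighborhoods and
$\overline{A\bs B}\cap\overline{B\bs A}=\emptyset$. Let $\gamma$ be an injective
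holomorphic map on a fixed neighborhood of $A\cap B$ that is sufficiently close
to the identity. Then $\gamma\circ\beta=\alpha$ near $A\cap B$, where $\alpha$
and $\beta$ are injective holomorphic maps on fixed neighborhoods of $A$ and $B$
which tend to the identity with $\gamma$. If the manifold is $\C^n$ and $\gamma$
preserves some of the coordinates, then $\alpha$ and $\beta$ can be chosen to
preserve them.
\end{theorem}

\begin{theorem}
\label{AL}
{\rm (a) (\cite{AL,FRosay})} If $n\ge2$, $\Phi$ is injective and holomorphic
near a compact convex set $T\subset\C^n$, and $\Phi(T)\subset\C^n$ is
polynomially convex, then $\Phi$ is a uniform limit on $T$ of automorphisms.

{\rm (b) (\cite[Theorem 2.3]{Kut}; see also \cite[\S1]{FK})} Let $n\ge3$, and
let $\Phi_t$ be an isotopy of injective holomorphic maps on a neighborhood of a
compact set $K\subset\C^n$, with $\Phi_0=\id$. If every $\Phi_t$ preserves the
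first coordinate and every $\Phi_t(K)$ is polynomially convex, then $\Phi_1$ is
a uniform limit on $K$ of automorphisms preserving the first coordinate.
\end{theorem}

Let $\rho$ be a smooth strongly plurisubharmonic function on an open subset of
a complex manifold. If $0$ is a regular value and $\{\rho\le\mu\}$ is compact
for some $\mu>0$, we call $\{\rho\le0\}$ a {\em strongly pseudoconvex compact}.
We call $(\rho,a,b)$ a {\em noncritical triple} if $a<b$, $\rho$ has no critical
values in $[a,b]$, and $\{\rho\le b'\}$ is compact for some $b'>b$.

\begin{definition}
\label{cap}
Strongly pseudoconvex compacts $A\subset A'=\{\rho'\le0\}$ form a {\em cap pair}
if there are an open set $O$ and a map $z=(\lambda,w)$, holomorphic near
$A'\cup \overline O$, with the following properties.
\begin{itemize}
\item[(i)] The map $z$ takes $O$ biholomorphically onto a ball, $\lambda$ is
its first component, and $\rho'$ is strongly convex in these coordinates.
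\item[(ii)] The {\em cap} $Q=A'\cap O\cap\{\re\lambda\ge-2\}$ is compact and
meets $\{\re\lambda=-2\}$.
\item[(iii)] $A'\bs A\subset Q\cap\{\re\lambda>1\}$.
\end{itemize}
We identify $O$ with the ball and put $A^-=A'\bs(Q\cap\{\re\lambda>-1\})$.
\end{definition}

The cap is convex. Theorem \ref{splitting} applies to $A^-$ and $Q$, whose
intersection is $Q[-1]$. The set $\overline{A'\bs Q}$ does not meet
$O\cap\{\re\lambda>-2\}$.

\begin{lemma}
\label{chain}
If $(\rho,a,b)$ is a noncritical triple and $a'<a$, then $\{\rho\le a\}$ and
$\{\rho\le b\}$ are joined by a finite chain of cap pairs with caps in
$\{\rho>a'\}$. The sets of the chain are sublevel sets of functions that are
strongly plurisubharmonic near $\{\rho\le b\}$.
\end{lemma}

\begin{proof}
Let $c\in[a,b]$ and $\rho(p)=c$. There are coordinates centered at $p$ in which
$\rho-c-\re z_1$ is a positive definite Hermitian form up to terms of higher
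order. This is a condition on the $2$-jet, so the coordinates can be chosen
holomorphic on the Stein manifold $\{\rho<b'\}$. Let $O$ be a small coordinate
ball. The sets $O\cap\{\rho\le c,\ \re z_1\ge-4\eta\}$ shrink to $p$ as
$\eta\to0$. For small $\eta$, divide the coordinates by $\eta$ and put
$\lambda=z_1/\eta+2$. Cover $\{\rho=c\}$ by finitely many of the sets
$O\cap\{\re\lambda>1\}$, and choose smooth functions $\chi_i\ge0$ supported in
them whose sum is $1$ near $\{\rho=c\}$. If $c_1<c_2$ are close to $c$, the sets
$\{\rho\le c_1+(c_2-c_1)\sum_{i\le j}\chi_i\}$ form a chain from
$\{\rho\le c_1\}$ to $\{\rho\le c_2\}$. Now use compactness of $[a,b]$.
\end{proof}

Formal structures can be composed, and those of diffeomorphisms can be inverted.
The end of a diffeotopy has a formal structure that is stationary off the
support. If $F'$ is $\cC^1$-close to a map $F$ into $\C^n$ with formal structure
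$\Theta_t$, then
\begin{equation}
\label{perturb}
   \Theta_t+d(F'-F)-t\,\dibar(F'-F)
\end{equation}
is a formal structure on $F'$. It is stationary wherever $\Theta_t$ is
stationary and $\dibar F'=0$. If $F$ is holomorphic near a compact set $K$ and
$\Theta_t$ is uniformly close to $dF$ on $K$, then $\chi\, dF+(1-\chi)\Theta_t$
is stationary near $K$ for a suitable cut-off function $\chi$.

Let $L\subset\C^n$ be compact. To {\em move $F$ relative to $L$} means to compose
it with finitely many diffeotopies of $\C^n$, each of which is either supported
off $L$ or is $\cC^1$-small on $\C^n$. It is always understood that the small
ones can be taken as small as we wish. Compactly supported $\cC^1$-small
perturbations of a proper embedding $F$ are of this kind. So are
reparametrizations by diffeotopies supported off $F^{-1}(L)$. The total
diffeotopy and its inverse are $\cC^1$-close to the identity on any given compact
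subset of the interior of $L$.

\begin{lemma}
\label{global}
Let $F\colon X\to\C^n$ be a formal embedding of a complex manifold,
$(\rho,a,b)$ a noncritical triple on $X$, and $L\subset\C^n$ a compact set.
Assume that $F$ is stationary near $\{\rho\le a\}$ and
$F^{-1}(L)\subset\{\rho<a\}$. Let $g$ be an embedding near $\{\rho\le b\}$, with
a formal structure, which has the same two properties. If $g$ is close enough
to $F$ on $\{\rho\le a\}$, then $F$ can be moved relative to $L$ so that it
agrees with $g$ near $\{\rho\le b\}$, together with the formal structure.
\end{lemma}

\begin{proof}
Choose $a'<a$ such that $(\rho,a',b)$ is noncritical and both preimages of $L$
lie in $\{\rho<a'\}$. By the Cauchy estimates, a cut-off and \eqref{perturb}, a
small perturbation makes $F$ stationary and equal to $g$ on a neighborhood $V$ of
$\{\rho\le a'\}$. Let $r_t$ be an isotopy which shrinks a slightly larger
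sublevel set than $\{\rho\le b\}$ within itself into $V$ and is fixed near
$\{\rho\le a'\}$. The embeddings $F\circ r_t$, followed by $g\circ r_{1-t}$,
join $F$ to $g$. The points that move never meet $L\cup F(\{\rho\le a'\})$, so
this isotopy is induced by a diffeotopy supported off that set. Near
$\{\rho\le b\}$ we now have two formal structures on $g$, and they agree near the
deformation retract $\{\rho\le a'\}$. They are therefore homotopic. Since one of
them extends to $X$, so does the other.
\end{proof}

\section{Extending analytic sets across convex sets}
\label{convex}
The results of this section are needed only for convex sets in $\C^n$. The proof
is by induction on the dimension, and each step adds a real parameter.

Write $\C^n=\C^l\times\C^k$, $k\ge1$, with coordinates $(s,z)$, and put
$\E=\R^l\times\C^k$. A map is {\em vertical} if it preserves $s$. A {\em convex
family} is a compact set $Q\subset\E$ with convex fibers $Q_s$, and its {\em base}
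is its projection to $\R^l$. If $(s^0,z^0)\in\E\bs Q$, there is a function
\begin{equation}
\label{cut}
   \lambda=\ell(z)-c-c'\sum_i(s_i-s_i^0)^2,
\end{equation}
with $\ell\ne0$ complex linear and $c,c'\in\R$, such that $\re\lambda<0$ on $Q$
and $\re\lambda(s^0,z^0)>0$. Indeed, separate $z^0$ from $Q_{s^0}$ and take $c'$
large. Hence $Q$ has a basis of neighborhoods in $\E$ that are convex families.

Throughout, $W$ is a closed analytic subset of an open set $U\subset\C^n$.
We assume that it is {\em thin}: no fiber $W_s$, $s\in\C^l$, has interior points.

\begin{definition}
\label{Wemb}
Let $Q\subset Q'$ be compact sets in $\E$. A {\em $W$-embedding of $(Q',Q)$} is a
smooth vertical embedding $\sigma$ of a neighborhood of $Q'$ in $\E$ into $U$,
with formal structures on the maps $\sigma(s,\cdot)$ that depend continuously on
$s$, such that
\begin{itemize}
\item[(a)] $\sigma$ is stationary near $Q\cup(Q'\cap\sigma^{-1}(W))$, and
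\item[(b)] $\sigma(Q')\cap W$ is polynomially convex.
\end{itemize}
It is {\em regular} if these data are given, and satisfy (a), on neighborhoods
in $\C^n$, and $\sigma$ agrees with a polynomial map near the set in (a).
\end{definition}

Suppose that $\sigma$ is regular, or that $l=0$. If $U'$ is a small neighborhood
of $Q'$ in $\C^n$, then $W'=U'\cap\sigma^{-1}(W)$ is a thin analytic set, and
$\sigma(W')$ lies in a polynomially convex set near which $\sigma^{-1}$ is
holomorphic. Let $\sigma'$ be a $W'$-embedding of $(Q'',Q)$ into $U'$ which is
close to the identity on $Q$. By (P2), $\sigma\circ\sigma'$ is then a
$W$-embedding of $(Q'',Q)$. It is regular if both factors are.

\begin{lemma}
\label{generic}
There are vertical polynomial maps $\theta$, arbitrarily close to the identity
on any given ball, such that $\theta^{-1}(W)$ meets every complex line in every
fiber $\{s\}\times\C^k$ in a discrete set.
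\end{lemma}

\begin{proof}
Let $\cP$ be the space of polynomial maps $\C^k\to\C^k$ of degree at most $2n$,
and put $\theta_h(s,z)=(s,z+h(z))$ for $h\in\cP$. Consider the locally analytic
set of all $(h,s,z,v)$ with $v\ne0$ and $\theta_h(s,z+jv)\in W$ for
$j=0,\ldots,2n$. The values of $h$ at these $2n+1$ points are independent and
$W$ is thin, so this set has dimension at most $\dim\cP+n+k-(2n+1)<\dim\cP$.
Choose a small $h$ outside its projection to $\cP$. Then $\theta_h^{-1}(W)$
contains no open piece of a line in a fiber.
\end{proof}

By (P2) and (P3), such a map is a regular $W$-embedding of $(Q,Q)$ for a given
convex family $Q\subset U$.

\begin{lemma}
\label{regular}
If $Q\subset Q'$ are convex families, every $W$-embedding $\sigma$ of $(Q',Q)$
is a uniform limit on $Q'$ of regular ones.
\end{lemma}

\begin{proof}
The set $K=Q\cup(Q'\cap\sigma^{-1}(W))$ is polynomially convex by (P3) and (P4).
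Choose a polynomially convex neighborhood $K'$ of $K$ in $\E$ near which $\sigma$
is stationary, and a cut-off function $\chi$ that is supported in the interior of
$K'$ and equals $1$ on an open set $V\supset K$. Approximate $\sigma$ on $K'$ by a
vertical polynomial map $P$. Extend $\chi$, the $z$-component of $\sigma$ and the
formal structures so that they do not depend on $\im s$, and put
$\wt\sigma=\chi P+(1-\chi)\sigma$.

For real $s$ the fiber maps of $\wt\sigma$ are $\cC^1$-close to those of $\sigma$.
So $\wt\sigma$ is an embedding near $Q'$ in $\C^n$, and
$Q'\cap\wt\sigma^{-1}(W)\subset V$. Formula \eqref{perturb} gives (a). Fix in
advance a polynomially convex neighborhood $Y\subset\sigma(V)$ of
$\sigma(Q')\cap W$ in $\E$. For a close approximation we have
$\wt\sigma(Q')\cap W\subset Y\subset\wt\sigma(V)$. Thus $\wt\sigma^{-1}$ is
holomorphic near $Y\cap W$, and (b) follows from (P2).
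\end{proof}

The next two statements are proved together, by induction on $k$.

\begin{proposition}
\label{inflate}
Let $Q\subset Q'$ be convex families with the same base, and let $Q\subset U$.
There are regular $W$-embeddings of $(Q',Q)$ which are arbitrarily close to the
identity on $Q$.
\end{proposition}

\begin{lemma}
\label{MainLemma}
Write $z=(\lambda,w)\in\C\times\C^{k-1}$. Let $Q$ be a convex family whose
nonempty fibers all meet $\{\re\lambda<0\}$, and assume that
$Q[0]\subset U\subset\B$, where $\B\subset\C^n$ is a ball. For every $\e>0$ there
is a $W$-embedding $\sigma$ of $(Q,Q[-\e])$ with the following properties.
\begin{itemize}
\item[(i)] $|\sigma-\id|<\e$ on $Q[-\e]$, and $\re\lambda\circ\sigma>-2\e$ on the
rest of $Q$.
\item[(ii)] If $l=0$, there is a holomorphic map $\Xi\colon\B\to\C^n$ such that
$|\Xi-\id|<\e$ on $\B[-\e]$ and $|\Xi\circ\sigma-\id|<\e$ on
$Q\cap\sigma^{-1}(W)$.
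\end{itemize}
\end{lemma}

\begin{proof}[Lemma \ref{MainLemma} implies Proposition \ref{inflate} for the same $k$]
Choose finitely many functions $\lambda_i$ of the form \eqref{cut} such that
$\max_i\re\lambda_i$ is negative on $Q$ and positive on $Q'\bs U$. The convex
families $Q^{(j)}=Q'\cap\bigcap_{i>j}\{\re\lambda_i\le0\}$ increase from
$Q^{(0)}\subset U$ to $Q'$. A vertical polynomial automorphism, affine in $z$,
makes $\lambda_j$ the first fiber coordinate, and then $Q^{(j-1)}=Q^{(j)}[0]$.
Apply Lemmas \ref{MainLemma} and \ref{regular} for $j=1,2,\ldots$, each time to
the preimage of $W$ under the map already constructed, and compose.
\end{proof}

\begin{proof}[Proof of Lemma \ref{MainLemma}]
If $k\ge2$, we assume Proposition \ref{inflate} for $k-1$. Replacing $W$ by
$\theta^{-1}(W)$, with $\theta$ from Lemma \ref{generic}, we may suppose that $W$
meets all lines in the fibers in discrete sets. (Work with a smaller $\e$ and a
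larger ball, and replace $\sigma$ and $\Xi$ at the end by $\theta\circ\sigma$ and
$\Xi\circ\theta^{-1}$.) After rescaling $w$ we have $|w_j|<1/2$ on $\B$.

Choose convex families $Q\subset Q^1\subset\cdots\subset Q^5$, each a
neighborhood in $\E$ of the preceding one, and $c_0>0$, such that
$Y=Q^5[c_0]\subset U$. We may assume that $\e<c_0$, and that the
$\e$-neighborhood in $\E$ of each family lies in the interior of the next one.
The essential step is to create gaps in $W$ just beyond the level
$\re\lambda=0$.

\begin{sublemma}
\label{gaps}
There are a number $c\in(0,\e)$, a vertical embedding $\sigma_1$ of a neighborhood
of $Q^3[c]$ in $\E$ into $Y$ with formal structures on the fibers, and a vertical
entire map $\Xi$, such that the following hold with
$W_1=Q^3[c]\cap\sigma_1^{-1}(W)$.
\begin{itemize}
\item[(1)] $\sigma_1$ is stationary near $Q^3[-c/2]\cup W_1$, and
$|\sigma_1-\id|<\e$ on $Q^3[-c/2]$. It preserves $\lambda$ where
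$\re\lambda\le0$, and it preserves the condition $\re\lambda>0$.
\item[(2)] $|\Xi-\id|<\e$ on $\B[-c/2]$, and $|\Xi\circ\sigma_1-\id|<\e$ on $W_1$.
\item[(3)] For every $s$, each of the intervals $(0,c/2)$ and $(c/2,c)$ contains
a {\em free level}, that is, a value which $\re\lambda$ does not take on
$(W_1)_s$.
\end{itemize}
\end{sublemma}

\begin{proof}
If $k=1$, the fibers of $W\cap Y$ are finite, and we take $\sigma_1=\Xi=\id$.
The same choice works, with a small $c$, if the slice
$Q_0=Q^4\cap\{\re\lambda=0\}$ is empty. So let $m=k-1\ge1$ and
$Q_0\ne\emptyset$. We shall choose a map $\sigma_0$, the number $c$, an exponent
$N$, a polynomial map $P^*$ and an exponent $M$, in this order.

{\em Step 1: Passing to a polydisc.}
Regard $Q_0$ as a convex family with fibers in $\C^m$ and base
$T_0\subset\R^l\times \mathrm{i}\R$. The set $W$ is thin for this splitting. Put
$D=(6\overline\Delta)^m$. The inductive assumption and Lemma \ref{generic} give
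a regular $W$-embedding $\sigma_0$ of $(T_0\times D,Q_0)$ which preserves
$(s,\lambda)$, is close to the identity on $Q_0$, and is such that
$\sigma_0^{-1}(W)$ meets the lines in the $w$-space in discrete sets. We let it
take values in so small a neighborhood of $Q_0$ that it maps points of $\E$
into $Y$. Let $\cN$ be an open neighborhood of
$Q_0\cup((T_0\times D)\cap\sigma_0^{-1}(W))$ on which $\sigma_0$ is stationary
and equals a polynomial map $P_0$.

The differential of $\sigma_0$ with respect to $z=(\lambda,w)$ is block
triangular. Use the given formal structure in the $w$-block, and deform the
off-diagonal block linearly to its complex linear part. This gives formal
structures on the maps $\sigma_0(s,\cdot)$ that are stationary on $\cN$.

Choose a polynomially convex neighborhood $Y_0\subset\sigma_0(\cN)$ of
$\sigma_0(T_0\times D)\cap W$ in $\C^n$. Choose a compact neighborhood $T_1$ of
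$T_0$ in $\R^l\times\C$ such that $\sigma_0$ is defined near $T_1\times D$ and maps
\[
   W_0=(T_1\times D)\cap\sigma_0^{-1}(W)
\]
into $Y_0$. As $\sigma_0$ is close to the identity on $Q_0$, we have
$Q^3\cap\{\re\lambda=0\}\subset\sigma_0(Q_0)$. We can therefore fix $c\in(0,\e)$
and a compact neighborhood $B^+\subset\E\cap\{|\re\lambda|\le3c/2\}$ of
\[
   B=Q^3\cap\{|\re\lambda|\le c\}
\]
with the following properties. First,
$B^+\subset\sigma_0(\cN\cap\{\max|w_j|<3/4\})$. Second, $(s,\lambda')\in T_1$
whenever $(s,\lambda,w)\in B^+$ and $|\lambda'-\lambda|\le3c$. Third, $P_0$
changes by less than $\e/4$ on $T_1\times D$ when $\lambda$ changes by at most $3c$.

{\em Step 2: The tail.}
Let $N\ge2$ and $M\ge\max\{N,8/c\}$ be integers. Define automorphisms $H$ and $C$,
both preserving $(s,\lambda)$, as follows. The map $H$ adds $e^{M\lambda}$ to $w_1$.
The map $C$ sends $w$ to $x$, where $x_1=w_1$ and $x_j=w_j+(x_{j-1}/2)^N$. Thus
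$C\circ H$ is given by
\[
   x_1=w_1+e^{M\lambda},\qquad x_j=w_j+(x_{j-1}/2)^N\quad(2\le j\le m).
\]
The {\em tail} is the set $\cT=\{(\lambda,w)\in\C\times\Delta^m\colon|x_m|>2\}$.
On $\cT$ we have $|x_j|>2$ for all $j$, and $\re\lambda>0$.

For $|\omega|<1$ the function $g_\omega(u)=u+\log(2-\omega e^{-u})$ satisfies
$e^{g_\omega(u)}+\omega=2e^u$ and $|g_\omega(u)-u|\le2$ on $\{\re u>0\}$. It maps
this half-plane bijectively onto $\{v\colon|e^v+\omega|>2\}$, with inverse
$v+\log((1+\omega e^{-v})/2)$. Hence the equations
\[
   u_m=u,\qquad Nu_{j-1}=g_{w_j}(u_j)\quad(2\le j\le m),\qquad
   M\lambda=g_{w_1}(u_1)
\]
define a biholomorphism $(u,w)\mapsto(\lambda,w)$ of $\{\re u>0\}\times\Delta^m$
onto $\cT$, and $x_j=2e^{u_j}$. These formulas extend continuously to the closure.
With $\Lambda=MN^{m-1}$ they give
\begin{equation}
\label{tail}
   |u_j-N^{j-m}u|\le 4/N\quad(j<m),\qquad |\lambda-u/\Lambda|\le 4/M.
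\end{equation}

Let $Z$ be the compact set of all $(s,u)$ with $0\le\re u\le1$ such that, for some
$w\in\overline\Delta{}^m$, the corresponding point $(s,\lambda,x)$ lies in $W_0$.
Consider the windows $\{0\le\re u\le1,\ \nu\le\im u\le\nu+2\}$, where $\nu$ is an
integer. We claim that for large $N$, and for all $M$, $s$ and $\nu$, the part of
$Z_s$ in a window projects to sets of length less than $1$ on both axes.

Indeed, the projection of the compact set $W_0$ along $x_m$ has finite fibers.
Given $\eta>0$, cover a fiber by open discs whose radii have sum less than $\eta$.
The same discs cover all nearby fibers. By the Lebesgue number lemma, such a cover
exists for the $x_m$-values of $W_0$ over any set of sufficiently small diameter in
the variables $(s,\lambda,x_1,\ldots,x_{m-1})$. By \eqref{tail}, these variables
change by $O(1/N)$ when $s$ is fixed, $u$ runs through a window and $w$ runs
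through $\overline\Delta{}^m$. Since $u\mapsto x_m=2e^u$ is uniformly bi-Lipschitz
on the windows, the claim follows. We fix such an $N$.

{\em Step 3: Opening the gaps.}
Fix $s$. By the claim, $Z_s$ misses a horizontal segment across the strip at some
height $y_\nu\in(\nu,\nu+1)$, and a vertical segment
$\{\re u=r_\nu,\ \nu\le\im u\le\nu+2\}$ with $0<r_\nu<1$. We take $r_\nu=1/2$ for
large $|\nu|$. These segments contain a staircase, which follows $\re u=r_\nu$
between the heights $y_\nu$ and $y_{\nu+1}$. A small perturbation turns it into a
smooth graph $\re u=r(\im u)$, with $0<r<1$, that misses $Z_s$. A thin band around
this graph misses $Z_{s'}$ for all $s'$ near $s$. Choose a smooth function of $u$
which is nondecreasing in $\re u$, equals $0$ to the left of the band, and equals
$1$ to the right of it.

Combine finitely many such functions $\phi_i$ by a partition of unity $\chi_i(s)$
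near the base of $Y$, chosen so that at most $l+1$ of the $\chi_i$ are nonzero at
any point. The function $\phi(s,u)=\sum\chi_i(s)\phi_i(u)$ vanishes for small
$\re u$, equals $1$ for $\re u\ge1$, and satisfies $d_u\phi=0$ near $Z$. It takes at
most $2^{l+1}$ values on each $Z_s$.

Let $\kappa$ be the vertical diffeomorphism of $\{w\in\Delta^m\}$ which is the
identity off the tail, and whose inverse on the tail is
\[
   (u,w)\longmapsto\bigl(u+2c\Lambda\,\phi(s,u),\,w\bigr).
\]
Replacing $d_u\phi$ by $(1-t)d_u\phi$ in the differential gives a formal
structure, because $\phi$ is nondecreasing in $\re u$.

The map $\iota=C^{-1}\circ\sigma_0^{-1}$ is holomorphic near $B^+\cup Y_0$, and it
sends $B^+$ into $\{w\in\Delta^m\}$. By \eqref{tail} we have $\re u\le2c\Lambda$
at the tail points of $\iota(B^+)$. So $\kappa$ sends them into $\{\re u<1\}$, and
it changes $\lambda$ by at most $2c+8/M\le3c$. Consequently $|x_m|\le2e<6$ on all of
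$\kappa\circ\iota(B^+)$. Descending induction gives $|x_j|<6$ for all $j$, and
\begin{equation}
\label{seven}
   |e^{M\lambda}|\le7\quad\text{on }\kappa\circ\iota(B^+).
\end{equation}
Therefore
\[
   \gamma=\sigma_0\circ C\circ H\circ\kappa\circ\iota
\]
is a vertical embedding of a neighborhood of $B^+$ in $\E$ into $Y$. It is
stationary near $B^+\cap\gamma^{-1}(W)$.

Let $p\in B^+\cap\gamma^{-1}(W)$. If $\iota(p)$ is not in the tail, then
$\re\lambda(p)\le2/M$ by \eqref{seven}. Otherwise $\kappa\circ\iota(p)$ has a
coordinate $u'\in Z_s$, and \eqref{tail} gives
$|\re\lambda(p)-2c\,\phi(s,u')|\le5/M$. Thus, in each fiber, the positive values of
$\re\lambda(p)$ lie in at most $2^{l+1}+1$ intervals of length $10/M$. For large
$M$ these cover neither $(0,c/2)$ nor $(c/2,c)$.

{\em Step 4: An approximate inverse.}
The polynomial map $P=P_0\circ C$ satisfies $P\circ\iota=\id$ on $B^+\cup Y_0$.
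Approximate $\iota$ on $Y_0$ by a polynomial map $P^*$ that preserves
$(s,\lambda)$, and put
\[
   \Xi=\id+P\circ H^{-1}\circ P^*-P\circ P^*.
\]
Let $p\in B^+$ and $q=\gamma(p)\in W$, and put $y=\kappa\circ\iota(p)$. Then
$q\in Y_0$ and $\iota(q)=H(y)$, so
\[
   H^{-1}(P^*(q))-y=P^*(q)-\iota(q).
\]
The points $y$ and $\iota(q)$ lie in compact sets that do not depend on $M$. We can
therefore fix $P^*$ so that $|\Xi(q)-P(y)|<\e/4$ for all $M$. The points $y$ and
$\iota(p)$ differ only in $\lambda$, and by at most $3c$. Hence $|P(y)-p|<\e/4$,
and $|\Xi\circ\gamma-\id|<\e/2$ on $B^+\cap\gamma^{-1}(W)$.

{\em Step 5: Gluing.}
Let $M\to\infty$. Then $\Xi\to\id$ on $\B[-c/2]$. On a fixed neighborhood of
$B[-c/2]$ in $\C^n$, the map $\gamma$ is given by the holomorphic map
$P\circ H\circ\iota$, which preserves $(s,\lambda)$ and tends to the identity; it is
stationary there. Theorem \ref{splitting}, applied to $Q^3[-c/2]$ and $B$, gives maps
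$\alpha$ and $\beta$ that preserve $(s,\lambda)$, tend to the identity, and satisfy
$\gamma\circ\beta=\alpha$. Put $\sigma_1=\alpha$ near $Q^3[-c/2]$ and
$\sigma_1=\gamma\circ\beta$ near $B$. This map is injective on each of the two sets,
and $\re\lambda$ separates the images of their differences. So it is an embedding,
and (1)--(3) hold for large $M$.
\end{proof}

We return to Lemma \ref{MainLemma}. By a partition of unity, choose a smooth section
$o(s)\in Q^1_s$ near the base of $Q$ with $\re\lambda(o(s))<0$. The pairs $(s,t)$
for which $t\in(0,c)$ is a free level form an open set. By (3) and another partition
of unity there is a smooth function $\psi(s,t)$, nondecreasing in $t$, which is $0$
for $t\le0$ and $1$ for $t\ge c/2$, and such that the support of
$\partial\psi/\partial t$ consists of free levels. If $l=0$, we let $\psi$ rise from
$0$ to $1$ within a single interval of free levels. For $R>0$ put
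\[
   \Gamma(s,z)=\bigl(s,\ z+R\,\psi(s,\re\lambda)\,(z-o(s))\bigr).
\]
The function $\psi$ is nondecreasing along every ray from $o(s)$. So $\Gamma$ is a
vertical diffeomorphism, and replacing $d_z\psi$ by $(1-t)d_z\psi$ gives formal
structures that are stationary near $W_1$. For large $R$ the set $\Gamma^{-1}(Q)$
lies in $Q^1\cap\{\psi<1\}\subset Q^1[c/2]$. Put $\sigma=\sigma_1\circ\Gamma^{-1}$.
Condition (a) of Definition \ref{Wemb} and property (i) follow from (1). If $l=0$,
then $\Gamma^{-1}$ is the identity on $Q\cap\sigma^{-1}(W)$, and (ii) follows from (2).

It remains to verify (b), which by (P4) can be done for each $s$ separately. Choose a
free level $t\in(c/2,c)$. The set $X=(Y\cap W\cap\Xi^{-1}(Q^2))_s$ is polynomially
convex. Let $X'=X\cap\sigma_1(Q^3_s[t])$. If $\sigma_1(p)\in X'$, then $p$ is within
$\e$ of $Q^2_s$ by (2), and $\re\lambda(p)\ne t$. So $p$ is an interior point of
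$Q^3_s[t]$. Thus $X'$ is open and closed in $X$, and hence polynomially convex. By (2)
it contains $\sigma(Q_s)\cap W$. The map $\sigma^{-1}=\Gamma\circ\sigma_1^{-1}$ is
holomorphic near $X'$ in the fiber, and $\sigma(Q_s)\cap W$ is the set of points of
$X'$ which it sends to $Q_s$. Now apply (P2).
\end{proof}

\section{Crossing noncritical levels in the target}
\label{sec-target}
From now on $l=0$, so a thin analytic set is simply a nowhere dense one.

\begin{proposition}
\label{target}
Let $(\rho,a,b)$ be a noncritical triple in $\C^n$ such that $\{\rho\le b\}$ is
polynomially convex, and let $a'<a$. Let $W$ be a closed nowhere dense analytic
subset of an open set $U\supset\{\rho\le a\}$. Then there are $W$-embeddings of
$(\{\rho\le b\},\{\rho\le a'\})$ into $U$ that are arbitrarily close to the identity
on $\{\rho\le a'\}$.
\end{proposition}

\begin{proof}
The sets of the chain in Lemma \ref{chain} are polynomially convex by (P1). Since
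$W$-embeddings can be composed, it suffices to consider a cap pair $(A,A')$ with $A'$
polynomially convex and $A\subset U$, and to find a $W$-embedding of $(A',A^-)$ that
is close to the identity on $A^-$.

Let $A'_\mu=\{\rho'\le\mu\}$, and define $Q_\mu$ and $A^-_\mu$ from $A'_\mu$ as in
Definition \ref{cap}. Fix $\mu>0$ so small that $A'_{4\mu}$ is polynomially convex,
$Q_{4\mu}$ lies in an open ball $O'\Subset O$, and
\[
   Y=A'_{4\mu}\bs(Q_{4\mu}\cap\{\re\lambda>1\})\subset U.
\]
The set $Y$ is polynomially convex: apply (P1) to the function that equals
$\max\{\re\lambda,0\}$ near the cap and $0$ elsewhere.

Choose a compact convex neighborhood $Q^+\subset O'\cap\{\rho'<3\mu\}$ of $Q_{2\mu}$.
Apply Lemma \ref{MainLemma} in the chart $O=\B$ to $Q^+$ and the open set
$O'\cap\operatorname{int}Y$. We obtain an embedding $\gamma$ and a map $\Xi$. As
$\e\to0$, $\gamma$ tends to the identity on a fixed neighborhood of $Q_{2\mu}[-1]$.
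Theorem \ref{splitting} for $A^-_{2\mu}$ and $Q_{2\mu}$ gives
$\gamma\circ\beta=\alpha$. Let $\sigma$ equal $\alpha$ near $A^-_{2\mu}$ and
$\gamma\circ\beta$ near $Q_{2\mu}$. It maps $A'_{2\mu}$ into $Y$, and it maps
$Q_{2\mu}\bs A^-_{2\mu}$ into $\overline{O'}\cap\{\re\lambda\ge-5/4\}$. This fixed
compact set misses the closure of $A'_{2\mu}\bs Q_{2\mu}$, and for small $\e$ it also
misses the image of that closure under $\alpha$. Hence $\sigma$ is an embedding near
$A'_{2\mu}$. It inherits from $\gamma$ a formal structure that is stationary near
$A^-_{2\mu}$ and near the preimage of $W$.

To prove that $\sigma(A')\cap W$ is polynomially convex, choose a convex function
$\wt\rho$ on the whole coordinate space which equals $\rho'$ near $\overline{O'}$.
Let $\chi$ be a smooth function on $\R$ that equals $0$ below $-7/4$ and $1$ above
$-3/2$. Put
\[
   \varphi=\rho'+\chi(\re\lambda)\,(\wt\rho\circ\Xi-\rho')\quad\text{on }O',
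\]
and $\varphi=\rho'$ on the rest of a neighborhood of $Y$. For small $\e$ the map $\Xi$
is $\cC^2$-close to the identity on $O'[-1/2]$, so $\varphi$ is plurisubharmonic near
$Y$. Moreover $|\varphi\circ\sigma-\rho'|<\mu$ on $A'_{2\mu}\cap\sigma^{-1}(W)$. The
set $X=Y\cap W\cap\{\varphi\le\mu\}$ is polynomially convex. The last inequality shows
that $X\cap\sigma(A'_{2\mu})$ is open and closed in $X$ and contains
$\sigma(A')\cap W$. Since $\sigma^{-1}$ is holomorphic near it, (P2) completes the
proof.
\end{proof}

\section{Crossing noncritical levels in the source}
\label{sec-source}
We first show that polynomial convexity can always be regained in positive
codimension. The input is the following case of \cite[Theorem 1.1(b)]{DF}, for the
function $|z-p|^2-r^2$. The omission of the ball is ensured by
\cite[Lemma 5.5(ii)]{DF}; for curves see \cite{DF07}.

\begin{theorem}
\label{DFthm}
{\rm (Drinovec Drnov\v sek and Forstneri\v c)}
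Let $D$ be a relatively compact, smoothly bounded, strongly pseudoconvex domain in a
Stein manifold of dimension less than $n$, and let $B\subset\C^n$ be a closed ball.
Every continuous map $\overline D\to\C^n\bs B$ that is holomorphic in $D$ is a locally
uniform limit of proper holomorphic maps $D\to\C^n$ whose images miss $B$.
\end{theorem}

\begin{lemma}
\label{hull}
Let $A$ be a strongly pseudoconvex compact in a manifold of dimension $d<n$, let $f$
be a holomorphic embedding of a neighborhood of $A$ in $\C^n$, and let $L$ be a
polynomially convex set with $f(bA)\cap L=\emptyset$. Then $f$ is a uniform limit, on
a fixed neighborhood of $A$, of holomorphic embeddings $g$ for which $g(A)$ and
$L\cup g(A)$ are polynomially convex.
\end{lemma}

\begin{proof}
Write $A_t=\{\rho\le t\}$, with $A=A_0$. Choose $\delta>0$ such that $f$ is an
embedding near $A_{3\delta}$ and $f(\{0\le\rho\le3\delta\})$ misses $L$. Let $\cP$ be
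the Banach space of uniform limits on $A_{3\delta}$ of maps to $\C^n$ that are
holomorphic near $A_{3\delta}$. For a closed ball $B$ disjoint from $L$, let $\cP_B$
be the set of $g\in\cP$ whose image misses $B$. Let $\cP'_B$ be the set of those $g$
for which the hull of $L\cup g(A_{3\delta})$ misses $B$. Both sets are open.

By Theorem \ref{DFthm}, a dense subset of $\cP_B$ consists of maps whose image lies in
a closed analytic subset of $\C^n$ disjoint from $B$. These maps belong to $\cP'_B$ by
(P3). Hence $\cP_B\bs\cP'_B$ is nowhere dense. Apply Baire's theorem to the balls with
rational center and radius, both for $L$ and for the empty set. We get $g\in\cP$,
arbitrarily close to $f$, such that $g(A_{3\delta})$ and $L\cup g(A_{3\delta})$ are
polynomially convex. It is an embedding near $A_{2\delta}$.

Let $r$ be a holomorphic left inverse of $f$ near $f(A_{3\delta})$, given by a tubular
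neighborhood. The function that equals $\max\{\rho\circ r,0\}$ near $f(A_{3\delta})$
and $0$ near $L$ is plurisubharmonic near the union of these sets. If $g$ is close to
$f$, (P1) shows that the hull of $L\cup g(A)$ lies in $L\cup g(A_\delta)$. The same
construction with $g$ and $A_\delta$ in place of $f$ and $A_{3\delta}$ then shows that
this hull is $L\cup g(A)$. The argument applies equally to $L=\emptyset$.
\end{proof}

\begin{lemma}
\label{separation}
Let $n\ge3$ and $\lambda=z_1$. Let $B\subset\C^n\cap\{\re\lambda=0\}$ be a compact
convex set, $I=\lambda(B)$, and $M\subset I\times\C^{n-1}$ a compact set disjoint from
$B$ such that $B\cup M$ is polynomially convex. Then there is an automorphism $\Pi$ of
$\C^n$, preserving $\lambda$, with $z_n(\Pi(B))\cap z_n(\Pi(M))=\emptyset$.
\end{lemma}

\begin{proof}
After a translation of the fibers that is affine in $\lambda$, we have
$I\times\{0\}\subset B$. Let $q\in\C^{n-1}$ have a very large last coordinate. The
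complement of a polynomially convex set in $\C^{n-1}$ is connected and simply
connected, since $n-1\ge2$ (see \cite{F94}). For each $\lambda\in I$ choose a path from
$0$ to $q$ in $\C^{n-1}\bs M_\lambda$. It serves for nearby $\lambda$ as well. Divide
$I$ into intervals on each of which one path serves. At a division point the two paths
are homotopic in the complement of $M_\lambda$, and the homotopy also serves for nearby
$\lambda$. We obtain a continuous family $c_t(\lambda)\notin M_\lambda$ with $c_0=0$ and
$c_1=q$. Approximate it by a polynomial family, keeping $c_0=0$.

Keep $M$ fixed. Shrink the fibers of $B$ linearly towards $0$ until they are very
small, and then translate them by $c_t(\lambda)$. During the shrinking, the union with
$M$ is polynomially convex by (P2). For each $(\lambda,t)$ there is a polynomial whose
real part is negative on $M$ and positive at $(\lambda,c_t(\lambda))$. By compactness,
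Kallin's lemma (see \cite{Stout}) and (P4), the union is also polynomially convex during
the translation, if the fibers were made small enough. Apply Theorem \ref{AL}(b).
\end{proof}

\begin{proposition}
\label{source}
Let $n\ge3$, let $(\rho,a,b)$ be a noncritical triple in a manifold of dimension $d<n$,
and let $a'<a$. Let $f$ be a holomorphic embedding of a neighborhood of $\{\rho\le a\}$
in $\C^n$, and $L$ a polynomially convex set with $f^{-1}(L)\subset\{\rho<a'\}$. Then
$f$ is a uniform limit on $\{\rho\le a'\}$ of holomorphic embeddings $g$, defined near
$\{\rho\le b\}$, with $g^{-1}(L)\subset\{\rho<a'\}$.
\end{proposition}

\begin{proof}
By Lemma \ref{chain} it suffices to treat a cap pair $(A,A')$. Thus $f$ is an embedding
near $A$, and $f(bA\cup(Q\cap A))$ misses $L$. We seek an embedding $g$ near $A'$ that is
close to $f$ on $A^-$ and satisfies $g(Q)\cap L=\emptyset$. By Lemma \ref{hull} we may
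assume that $f(A)$ and $K=L\cup f(A)$ are polynomially convex. The set $Q[1]$ is open and
closed in $\{x\in A\colon z(x)\in z(Q[1])\}$, so $f(Q[1])$ is polynomially convex by (P2).

The normal bundle of $f$ is trivial near the convex set $Q[1]$. Restrict it to a
neighborhood of $A^-\cup Q[1]$ and extend it trivially across $Q$. We obtain a holomorphic
vector bundle over a Stein neighborhood of $A'$, and we identify the base with the zero
section. Over a neighborhood of $Q$ the total space has coordinates
$(\lambda,w,v)\in\C^n$. The tubular neighborhood theorem of Docquier and Grauert extends
$f$ to an injective holomorphic map $\Phi$ near $A^-\cup Q[1]$ in the total space.

Put $K_1=L\cup f(\overline{A'\bs Q})$. Choose a compact convex neighborhood $T\subset\C^n$
of $Q[1]$ so small that $\Phi(T)$ is polynomially convex and
\begin{equation}
\label{disjoint}
   K\cap\Phi(bT\cap\{\re\lambda=0\})=\emptyset,\qquad
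   K_1\cap\Phi(T\cap\{\re\lambda\ge-3/2\})=\emptyset.
\end{equation}
Choose a polynomially convex neighborhood $\wt K$ of $K$, and a compact neighborhood
$\wt K_1\subset\wt K$ of $K_1$, which still satisfy \eqref{disjoint}. Then choose a compact
convex neighborhood $B\subset\C^n$ of $Q$ with $B[0]\subset\operatorname{int}T$ and
$\Phi(B[0])\subset\operatorname{int}\wt K$. By Theorem \ref{AL}(a) there is an automorphism
$G$ as close to $\Phi$ on $T$ as we wish. All these relations then hold with $G$ in place
of $\Phi$.

Let $M=G^{-1}(\wt K_1)$, $B_0=B\cap\{\re\lambda=0\}$ and $I=\lambda(B_0)$. The part of
$G^{-1}(\wt K)$ over $I$ is polynomially convex and misses $bT$. Its portion inside $T$
contains $B_0$. Its portion $M'$ outside $T$ contains the part of $M$ over $I$. By (P2),
$B_0\cup M'$ is polynomially convex. Let $\Pi$ be given by Lemma \ref{separation} for $B_0$
and $M'$. The images of $\Pi(B)$ and $\Pi(M)$ under $(\lambda,z_n)$ are compact and do not
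meet over $\re\lambda=0$. So they do not meet over $|\re\lambda|\le\delta$, for some
$\delta\in(0,1/2)$.

Let $H$ be the shear which adds $e^{N\lambda}$ to $z_2$, and put
$\psi=\Pi^{-1}\circ H\circ\Pi$. As $N\to\infty$, $\psi$ tends to the identity on
$B[-\delta]$. For large $N$ we have
\begin{equation}
\label{avoid}
   \psi(B\cap\{\re\lambda\ge-3/2\})\cap M=\emptyset.
\end{equation}
For $\re\lambda\le-\delta$ this follows from \eqref{disjoint}. For $|\re\lambda|\le\delta$ it
holds because $H$ preserves $(\lambda,z_n)$. For $\re\lambda\ge\delta$ it holds because $H$
moves the points of $\Pi(B)$ out of any given compact set.

The map $\gamma=\Phi^{-1}\circ G\circ\psi$ is as close to the identity as we wish on a
neighborhood of $Q[-1]$ that does not depend on $G$ or $N$. Apply Theorem \ref{splitting} to
$A^-$ and $Q$ in the total space of the bundle, and put
\[
   g=\Phi\circ\alpha\ \text{ near }A^-,\qquad g=G\circ\psi\circ\beta\ \text{ near }Q.
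\]
The restriction of $g$ to the zero section is a holomorphic immersion. It is close to $f$ on
$A^-$, and it is injective on $A^-$ and on $Q$. The sets $B$ and $\wt K_1$ were chosen before
$G$. So for a close approximation, $g(A'\bs Q)\subset\wt K_1$ and
$\beta(Q\bs A^-)\subset B\cap\{\re\lambda\ge-3/2\}$. By \eqref{avoid}, $g(Q\bs A^-)$ misses
$\wt K_1$. Hence $g$ is injective on $A'$, and $g(Q)$ misses $L$.
\end{proof}

\section{Crossing a critical level}
\label{critical}
Let $\rho$ be a strongly plurisubharmonic Morse exhaustion function on a Stein manifold $X$.
By \cite[Lemma 2.1]{DF} we may assume that it equals its quadratic normal form near each
critical point. We also assume that the critical values are distinct. Consider a critical
point $p$, and normalize so that $\rho(p)=0$. For small $c_0>0$, \cite[Lemma 6.7]{ACTA} and
\cite[Lemma 3.1]{DF} provide a number $t_0\in(0,c_0)$, a totally real disc $E\ni p$ with
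$bE\subset\{\rho=-c_0\}$, and a smooth strongly plurisubharmonic function $\tau$ on
$\{\rho\le3c_0\}$, without critical values in $(0,3c_0)$, such that
\begin{gather}
   \{\rho\le-c_0\}\cup E\subset\{\tau\le0\}\subset\{\rho\le-t_0\}\cup E, \label{tau1}\\
   \{\rho\le c_0\}\subset\{\tau\le2c_0\}\subset\{\rho<3c_0\}. \label{tau2}
\end{gather}
By its defining formula, near $E\cap\{\rho>-t_0\}$ the function $\tau$ is a positive definite
quadratic form in the coordinates normal to $E$. If $p$ is a local minimum, take $E=\{p\}$ and
$t_0=c_0/2$, and let $\tau=\rho$ on the component containing $p$ and $\tau=\rho+t_0$ elsewhere.

\begin{proposition}
\label{handles}
Let $F\colon S\to\C^n$ be a formal embedding of a Stein manifold of dimension $d<n$.
\begin{itemize}
\item[(a)] Let $X=S$. Assume that $F$ is stationary near $\{\rho\le-t_0\}$, and that $L$ is a
compact set with $F^{-1}(L)\subset\{\rho<-c_0\}$. Then $F$ can be moved relative to $L$ so that
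it is stationary near $\{\tau\le\delta\}$ for some $\delta>0$.
\item[(b)] Let $X=\C^n$. If $F$ is holomorphic over $\Omega=\{\rho\le-t_0\}$, then it can be
moved relative to $\Omega$ so that it is holomorphic over $\{\tau\le\delta\}$ for some
$\delta>0$.
\end{itemize}
\end{proposition}

We need two lemmas.

\begin{lemma}
\label{straighten}
Let $(X,J_0)$ be a complex manifold, $\Sigma\subset X$ a compact smooth submanifold with
$\dim_\R\Sigma<\dim_\C X$, and $V\subset X$ a closed set containing $b\Sigma$. Let $J_t$ be a
path of complex structures on $TX|_\Sigma$ that starts at $J_0$, is constant near $V$, and is
such that $T\Sigma$ is totally real for $J_1$. Then there is a diffeotopy $\theta_t$, supported
off $V$, such that over $\Sigma$ the path $\theta_t^*J_0$ ends at $J_1$ and is homotopic to $J_t$
with fixed ends, relative to a neighborhood of $V$.
\end{lemma}

\begin{proof}
Write $J_t=G_t^*J_0$, where the $G_t$ are real bundle isomorphisms which equal the identity for
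$t=0$ and near $V$. We regard them as covering maps $e_t\colon\Sigma\to X$, at first equal to the
inclusion. We use the $h$-principles for totally real immersions and for immersions in positive
codimension. Both are relative, parametric and $\cC^0$-dense \cite{Gromov,EM}. So nothing changes
near $V$, and the moving part of $\Sigma$ stays away from $V$.

The first of them deforms $G_1|_{T\Sigma}$, through injective maps with totally real image, to
the differential of an immersion, which is an embedding by general position. Such a deformation
is induced by a path of complex linear isomorphisms of the tangent spaces of $X$. Composing $G_t$
with this path does not change $J_t$. So we may assume that $G_1=de_1$ on $T\Sigma$. The second
$h$-principle deforms the path $(e_t,G_t)$, with fixed ends, until $G_t=de_t$ on $T\Sigma$ for
every $t$. As $2\dim\Sigma+1<\dim_\R X$, a small perturbation makes every $e_t$ an embedding.
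Extend this isotopy to a diffeotopy with $d\theta_t=G_t$ along $\Sigma$.
\end{proof}

For submanifolds of $\C^d$, results like the next lemma are due to Forstneri\v c \cite{F94b} and
to L\o w and Wold \cite{LW}.

\begin{lemma}
\label{thin}
Let $S$ be a Stein manifold of dimension $d$, $V_0\subset S$ a compact $\cO(S)$-convex set, and
$\Sigma\subset S$ a compact totally real submanifold with $\dim\Sigma<d$ and
$b\Sigma\subset V_0$. Assume that $V_0\cup\Sigma=\{\varphi\le0\}$ for a smooth strongly
plurisubharmonic function $\varphi$ near this set. Then there is a diffeomorphism $\phi$,
arbitrarily $\cC^2$-close to the identity and supported in any given neighborhood of
$\Sigma\bs V_0$, such that $V_0\cup\phi(\Sigma)$ is $\cO(S)$-convex.
\end{lemma}

\begin{proof}
In this proof, convex means $\cO(S)$-convex. Fix a neighborhood $\cN$ of $V_0\cup\Sigma$ that is
relatively compact in the domain of $\varphi$. If $K$ is compact,
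$V_0\subset K\subset V_0\cup\Sigma$ and $\wh K\subset\cN$, then $K$ is convex. Indeed,
$\wh K\bs K\subset\Sigma$ by (P1). Every point of $\Sigma$ is a local peak point, so $\wh K\bs K$
is empty by Rossi's local maximum principle. Small compact subsets of $\Sigma$ are convex by the
same argument, applied to the squared distance to $\Sigma$. Both statements persist when $\Sigma$
and these functions are transported by a $\cC^2$-small diffeomorphism supported in $\cN\bs V_0$.

Triangulate $\Sigma$ so finely that all simplices are convex, and so is the union of $V_0$ with
the simplices that meet it. We add the other simplices in order of increasing dimension. Suppose
that the union $K$ obtained so far is convex, and let $D$ be the next simplex, so that
$bD\subset K$. Choose a convex compact neighborhood $K'\subset\cN$ of $K$. Approximate $D$ by a
real analytic simplex $D_0$. Since $\dim D_0<d$, there is a holomorphic function $h_0$, near a
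convex compact neighborhood $D^+\subset\cN$ of $D_0$, with $h_0=0$ and $dh_0\ne0$ on $D_0$.

Cover the part of the hull of $\overline\cN$ outside $\cN$ by finitely many small compact sets
$B_1,B_2,\ldots$, disjoint from $K'$, each of which is separated from $D^+$ by the real part of
a function in $\cO(S)$. Choose successively functions $h_i\in\cO(S)$ that are close to $h_{i-1}$
on $D^+$ and close to $1$ on $B_i$. At the $i$-th step, a $\cC^2$-small diffeomorphism supported
near $D$ and off $K$ moves $D$ into $K'\cup\{h_i=0\}$. By (P3) the hull of $K\cup D$ then misses
$B_i$. If the approximation is close enough, it still misses the earlier sets, by (P1). In the
end the hull lies in $\cN$, so $K\cup D$ is convex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{handles}]
In case (a) put $V=\{\rho\le-t_0\}$ and $\Sigma=E$. In case (b) we first make $F$ transverse to
$E$ and to $bE$ by a small translation, cut off far away. It remains holomorphic over $\Omega$ by
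(P2). Put $V=F^{-1}(\Omega)$ and $\Sigma=F^{-1}(E)$. Then
\[
   \dim\Sigma=\dim E-2(n-d)\le 2d-n\le d-1.
\]
In both cases $b\Sigma\subset V$.

{\em Step 1: Making $F$ stationary on $\Sigma$.}
Let $j_0$ and $J_0$ be the complex structures of $S$ and $\C^n$. Consider paths $(j_t,J_t)$ of
complex structures on $TS$ and $F^*T\C^n$ which start at $(j_0,J_0)$ and end at a pair for which
$dF$ is complex linear. A formal structure can be written as $\Theta_t=G_t\circ dF$, with real
automorphisms $G_t$ of $F^*T\C^n$, and it gives the path $(j_0,G_t^*J_0)$. Conversely, a path
$(g_t^*j_0,G_t^*J_0)$ gives the formal structure $G_t\circ dF\circ g_t^{-1}$. We choose the lifts
$g_t,G_t$ by parallel transport from the identity, so that stationary points correspond to
constant paths. All deformations below are constant near $V$. Those made over $\Sigma$ extend to
$S$ by the homotopy extension property.

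Suppose that $\phi_t$ and $\theta_t$ are diffeotopies of $S$ and $\C^n$ such that, over $\Sigma$,
the path $(\phi_t^*j_0,\theta_t^*J_0)$ is homotopic to $(j_t,J_t)$ with fixed ends. Run the first
path backwards and then the second one, and contract the resulting loop over $\Sigma$. This gives
a formal structure on $\theta_1\circ F\circ\phi_1^{-1}$ that is stationary on $\phi_1(\Sigma)$.

In case (a) we take $j_t=j_0$ and $\phi_t=\id$. The disc $F(E)$ is totally real for $J_1$ and has
dimension at most $d<n$. Lemma \ref{straighten} gives $\theta_t$, supported off $L\cup F(V)$.

In case (b) the diffeotopy $\theta_t$ must preserve $E$, so we first adjust the path. Over
$\Sigma$, let $\pi\colon\C^n\to N$ be the projection onto the real normal bundle of $F$. Give $N$
the complex structure for which $\pi G_1^{-1}$ is complex linear. By transversality $\pi$ has a
right inverse $\iota\colon N\to TE$. As $TE$ is totally real, there is a complex linear map
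$\pi'\colon\C^n\to N$ that agrees with $\pi$ on $TE$; we take $\pi'=\pi$ near $V$. The unipotent
maps
\[
   G'_t=\bigl(\id+t\,\iota(\pi'-\pi)\bigr)^{-1}
\]
are the identity on $TE$, and $\pi(G'_t)^{-1}=(1-t)\pi+t\pi'$.

Now $\pi G_t^{-1}$ and $\pi(G'_t)^{-1}$ are two paths of real surjections $\C^n\to N$ that lead
from $\pi$ to complex surjections. The space of real surjections $\C^n\to\C^{n-d}$ is
$(2d-1)$-connected, and the space of complex ones is $2d$-connected. So the space of such paths is
$(2d-2)$-connected. Since $\dim\Sigma\le2d-2$, the two families of paths over $\Sigma$ are
homotopic. Lifting the homotopy, we deform $G_t$ to $G'_tK_t$, where $K_0=\id$ and $\pi K_t=\pi$.
We then deform it to $G'_t$ through $G'_tK_{rt}$, $1\ge r\ge0$. At all times $\pi G_1^{-1}$ is
complex linear. Hence $G_1^*J_0$ preserves $dF(TS)$ and induces a complex structure on $TS$, and
we let $j_t$ be the path which this structure traces.

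We have arrived at a path $(j_t,J_t)$ with $J_t=(G'_t)^*J_0$ over $\Sigma$. Choose a diffeotopy
$\theta_t$, supported off $\Omega$, which fixes $E$ pointwise and has differential $G'_t$ along
$F(\Sigma)$. The space $TE$ is totally real for $J_1$, so $T\Sigma$ is totally real for $j_1$.
Lemma \ref{straighten} gives $\phi_t$, supported off $V$. The preimage of $E$ under the new
embedding is $\phi_1(\Sigma)$, and we call it $\Sigma$ again. It is now totally real.

{\em Step 2: Convexity and flatness.}
Put $\varphi=\tau$ in case (a) and $\varphi=\tau\circ F$ in case (b). In case (b) the function
$\varphi$ is strongly plurisubharmonic near $V$, where $F$ is holomorphic. The same holds along
$\Sigma\bs V$, where $d\tau=0$ and $dF$ is complex linear. By \eqref{tau1} we have
$\{\varphi\le0\}=V_0\cup\Sigma$, where $V_0=V\cap\{\varphi\le0\}$ is $\cO(S)$-convex. Let $\phi$ be
given by Lemma \ref{thin}, with support off $V$. As $\Sigma$ is totally real, a $\cC^1$-small change
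of $\phi$ that keeps its values on $\Sigma$ makes $d\phi$ complex linear along $\Sigma$. Replace $F$
by $F\circ\phi^{-1}$. It is still stationary near $V$ and on the new $\Sigma$, and
$\{\varphi\le0\}$ is now $\cO(S)$-convex.

In both cases we can make $\dibar F$ vanish to infinite order along $\Sigma$, by a $\cC^1$-small
change near $\Sigma$ and off $V$ that preserves $F$ and $dF$ on $\Sigma$ (see \cite{HW}). Indeed,
extend $\Sigma$ locally to a totally real submanifold of dimension $d$, take almost holomorphic
extensions of the restriction of $F$, and patch them by a partition of unity that is almost
holomorphic along $\Sigma$. In case (b), transversality shows that $F^{-1}(E)$ and
$\{\varphi\le0\}$ do not change.

{\em Step 3: Approximation.}
We follow the method of H\"ormander and Wermer \cite{HW}. Near $\Sigma\bs V$ the function $\varphi$
is comparable with the squared distance to $\Sigma$, and $\dibar F=0$ near $V$. Hence $\dibar F$ and
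its derivatives are $O(\delta^\nu)$, for every $\nu$, on the Stein domain $\{\varphi<4\delta\}$.
H\"ormander's $L^2$-estimate holds on these domains with a constant independent of $\delta$.
Together with interior estimates, it gives a solution of $\dibar u=\dibar F$ whose $\cC^1$-norm on
$\{\varphi\le3\delta\}$ is $O(\delta^\nu)$ for every $\nu$. Let $\chi$ be a smooth function equal to
$1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. The map
\[
   F_\delta=F-\chi(\varphi/\delta)\,u
\]
is holomorphic on $\{\varphi<2\delta\}$, and it is $O(\delta^\nu)$-close to $F$ in $\cC^1$. On that
set its formal structure \eqref{perturb} is uniformly close to $dF_\delta$. So we can make it
stationary near $\{\varphi\le3\delta/2\}$. This proves (a).

In case (b), for small $\delta$ the set $\{\varphi\le3\delta/2\}$ is $\cO(S)$-convex by (P1), and it
contains $F_\delta^{-1}(\{\tau\le\delta\})$. The latter set is therefore $\cO(S)$-convex by (P2).
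\end{proof}

\section{Proof of Theorem \ref{Main2}}
\label{proof}
Let $S$ and $n$ be as in the theorem. By (P1) and (P2), a formal embedding that is holomorphic over
$L$ is also holomorphic over every polynomially convex subset of some neighborhood of $L$.

\begin{lemma}
\label{bigstep}
Let $F$ be a formal embedding that is holomorphic over a polynomially convex set $L$.
\begin{itemize}
\item[(a)] Given a compact set $K\subset S$, one can move $F$ relative to $L$ so that it becomes
holomorphic over a polynomially convex set containing $L$ and the image of $K$.
\item[(b)] Given a closed ball in $\C^n$, one can move $F$ relative to $L$ so that it becomes
holomorphic over this ball.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose an exhaustion function $\rho$ on $S$ as in \S\ref{critical}, with regular value $0$, such
that $F^{-1}(L)\subset\{\rho<0\}$ and $F$ is stationary near $\{\rho\le0\}$. We raise the level up to
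which $F$ is stationary. The small diffeotopies are chosen so that the inclusion
$F^{-1}(L)\subset\{\rho<0\}$ persists.

An interval $[a,b]$ without critical values is crossed by Proposition \ref{source}, with $a'$ close
to $a$, followed by Lemma \ref{global} for the triple $(\rho,a',b)$. At a critical value we choose
$c_0$ small and come within $t_0$ of that value. We then apply Proposition \ref{handles}(a), and treat
the noncritical triple $(\tau,\delta,2c_0)$ as before. By \eqref{tau2} this takes us past the critical
value. After finitely many steps $F$ is stationary near a regular sublevel set $A\supset K$. By Lemma
\ref{hull} and a cut-off, a small perturbation makes $L\cup F(A)$ polynomially convex. The preimage of
this set is $A$, so $F$ is holomorphic over it.

(b) Choose $\rho$ on $\C^n$ as in \S\ref{critical}, with regular value $0$, such that
$L\subset\{\rho<0\}$ and $F$ is holomorphic over $\{\rho\le0\}$. Suppose that $F$ is holomorphic over
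$\{\rho\le a\}$ and that $(\rho,a,b)$ is noncritical. Let $U$ be the interior of a polynomially convex
neighborhood of $\{\rho\le a\}$ over which $F$ is holomorphic. Since $F$ is proper, $W=F(S)\cap U$ is a
closed complex submanifold of $U$. Let $\sigma$ be given by Proposition \ref{target}, with $a'$ close
to $a$. It is injective and close to the identity on $\{\rho\le a'\}$, so
$\sigma^{-1}(L)\subset\{\rho<a'\}$.

Lemma \ref{global}, applied to the identity of $\C^n$, extends $\sigma$ from a neighborhood of
$\{\rho\le b\}$ to a diffeomorphism $\wt\sigma$ of $\C^n$ with a formal structure. The formal embedding
$\wt\sigma^{-1}\circ F$ is obtained by moving $F$ relative to $L$. The preimage of $\{\rho\le b\}$
under it is
\[
   F^{-1}\bigl(\sigma(\{\rho\le b\})\cap W\bigr).
\]
It is stationary near this set by Definition \ref{Wemb}(a), and the set is $\cO(S)$-convex by
Definition \ref{Wemb}(b) and (P2). So it is holomorphic over $\{\rho\le b\}$. At a critical value we
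apply Proposition \ref{handles}(b), and then the preceding argument to $(\tau,\delta,2c_0)$. Finitely
many steps take us beyond the given ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Exhaust $S$ by compact sets $K_1\subset K_2\subset\cdots$ whose interiors cover $S$. Put $F_0=F$, and
let $L_0$ be a polynomially convex neighborhood of $L$ over which $F$ is holomorphic. Applying parts
(a) and (b) of Lemma \ref{bigstep} in turn, we obtain formal embeddings $F_j$ and closed balls
$L_j=\{|z|\le R_j\}$, for $j\ge1$, such that
\begin{itemize}
\item[(i)] $F_j$ is holomorphic over $L_j$;
\item[(ii)] $L_{j-1}\cup F_j(K_j)\subset\{|z|<R_j-2\}$;
\item[(iii)] $F_j=\theta^j_1\circ F_{j-1}$, where $\theta^j_t$ is a move relative to $L_{j-1}$.
\end{itemize}
The maps $\theta_t^{j+1}$ and their inverses can be taken as $\cC^1$-close to the identity on
$\{|z|\le R_j-1\}$ as we wish, after all earlier choices have been made. Likewise, $\theta^1_t$ and its
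inverse are close to the identity near $L$.

Put $\Psi_j=(\theta^j_1\circ\cdots\circ\theta^1_1)^{-1}$, so that $\Psi_j\circ F_j=F$. If the errors
decrease fast enough, then $F_i(K_j)\subset\{|z|<R_j-1\}$ for all $i\ge j$. So $F_i$ is holomorphic
near $K_j$, and $F_i$ converges in $\cC^1$ on compact sets to a holomorphic map $f$. In the same way
$\Psi_j$ converges in $\cC^1$ on compact sets to an injective local diffeomorphism $\Psi$, and
$\Psi\circ f=F$. This identity shows that $f$ is an injective immersion. It also shows that $f$ is
proper, since $f^{-1}(K)\subset F^{-1}(\Psi(K))$ for every compact set $K\subset\C^n$. The
approximation statements hold if the errors are small. The concatenation of the paths
$\theta^j_t\circ F_{j-1}$, completed by $f$, joins $F$ to $f$.
\end{proof}

\section{Hypersurfaces and knots}
\label{applications}
It remains to find formal embeddings. Recall that a Stein manifold of dimension $d$ has a Morse
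exhaustion function with indices at most $d$, and hence the homotopy type of a CW complex of dimension
at most $d$.

\begin{lemma}
\label{smooth}
Let $S$ be a Stein manifold. If there is an injective map of complex vector bundles
$TS\to S\times\C^{n-1}$, then $S$ has a formal embedding in $\C^n$.
\end{lemma}

\begin{proof}
We have $2d<2n-1$. By the Smale--Hirsch theorem there is an immersion
$g\colon S\to\C^{n-1}\times\R$ whose differential is homotopic to the given map through injective real
linear maps. We show that $g$ is regularly homotopic to an injective immersion.

Let $\rho$ be a Morse exhaustion function with indices at most $d$, and let $r_t$ $(t\ge0)$ be its
negative gradient flow. Let $A\subset A'$ be regular sublevel sets, and suppose that $g$ is injective
on $A$. The compact set $\bigcap_t r_t(A')$ is a finite union of submanifolds of dimension at most $d$.
After an arbitrarily small perturbation, $g$ is injective on this set, and hence near it. So
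$g\circ r_T$ is injective on $A'$ for large $T$. Since $r_t(A)\subset A$, the maps $g\circ r_t$ are
embeddings near $A$. Thus they equal $\theta_t\circ g$ there, for a diffeotopy $\theta_t$ of the target.
The regular homotopy $\theta_t^{-1}\circ g\circ r_t$ $(0\le t\le T)$ is fixed near $A$, and it ends at an
immersion that is injective on $A'$. We repeat this along an exhaustion, with rapidly decreasing
perturbations. The limit is a smooth injective immersion, again denoted by $g$.

The map $F=(g,\rho)\colon S\to\C^{n-1}\times\R^2=\C^n$ is a proper embedding. Its differential is
homotopic to $(dg,0)$, and hence to the given complex linear map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} and Corollary \ref{examples}]
If $TS$ is trivial, apply Lemma \ref{smooth} and Theorem \ref{Main2} with $n=d+1\ge3$ and $L=\emptyset$.
Conversely, a closed complex hypersurface in $\C^{d+1}$ has a global defining function, so its normal
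bundle is trivial. A stably trivial complex bundle of rank $d$ over a complex of dimension at most $d$ is
trivial. This proves the theorem, and also part (d) of the corollary. In (a)--(c) the tangent bundle is
plainly trivial. Part (e) holds because complex bundles of a given rank over a complex of dimension at
most $3$ are classified by $c_1$.
\end{proof}

The space of injective complex linear maps $\C^d\to\C^{d+\nu}$ is $2\nu$-connected. So the hypothesis of
Lemma \ref{smooth} always holds for $n=[3d/2]+1$, and for $d\ge2$ Theorem \ref{Main2} gives the embedding
theorem of \cite{EG,Sch}.

\begin{proof}[Proof of Corollary \ref{knots}]
Open the knot to a smooth proper embedding $\R\to\R^3$ whose complement has fundamental group $G$. Its
product with the identity of $\R^{2d-1}$ is a proper embedding $F\colon\C^d\to\C^{d+1}$ whose complement has
the same group. Since $d+1\ge3$, we can identify $\R^3\times\R^{2d-1}$ with $\C^{d+1}$ so that $\R^3$ lies in
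the real subspace $\R^{d+1}$. The embedding $F$ has a formal structure, because $\C^d$ is contractible and
the space of injective real linear maps $\C^d\to\C^{d+1}$ is connected.

Let $L\subset\R^3$ be a finite union of based loops in the complement of the knot that generate $G$. As a
compact subset of $\R^{d+1}$ it is polynomially convex, and $F^{-1}(L)=\emptyset$. Let $f$ and $\Psi$ be
given by Theorem \ref{Main2}. As $\Psi$ is injective and $\Psi\circ f=F$, we have
$\Psi^{-1}(F(\C^d))=f(\C^d)$. If $\Psi$ is close to the identity on $L$, then $L$ misses $f(\C^d)$, and
$\Psi|_L$ is homotopic to the inclusion in the complement of $F(\C^d)$. Hence $\Psi$ induces a surjection of
$\pi_1(\C^{d+1}\bs f(\C^d))$ onto $G$. The group of a nontrivial knot is not abelian, whereas the complement
of a hyperplane has infinite cyclic fundamental group.
\end{proof}

\end{document}
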